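\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[english]{babel}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Optimal Aleksandrov maximum principle of order one]{The optimal Aleksandrov maximum principle for nonlocal equations of order one}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove the Aleksandrov--Bakelman--Pucci estimate, with the optimal exponent, for all symmetric stable operators of order one in non-divergence form.
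The kernels may be singular measures, may degenerate, and may depend on $x$ in an arbitrary way.

Subsolutions in $\R^n$ are controlled by the $L^p$ norm of the right hand side, divided by a determinant of the coefficients, for every $p>n$.
For parabolic equations the range is $p>n+1$.
These are exactly the ranges valid for the half-Laplacian, and no ellipticity constant enters the estimates.
The barriers are traces on $\R^n$ of solutions to complex Monge--Amp\`ere equations in $\CC^n$.

We deduce sharp Krylov estimates for Cauchy-driven stochastic integrals, and boundary regularity in $C^{1,\alpha}$ domains for equations with bounded measurable coefficients under the optimal integrability of the right hand side.
\end{abstract}

\maketitle

\section{Introduction and results}

This paper is about maximum principles for nonlocal equations of order one, and about their consequences for boundary regularity.
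Given a finite nonnegative measure $\mu$ on $S^{n-1}$, with total mass $|\mu|$, we set
\begin{equation}\label{op}
L_\mu u=\int_{S^{n-1}}L_\theta u\,d\mu(\theta),\qquad
L_\theta u(x)=\int_0^\infty\frac{u(x+r\theta)+u(x-r\theta)-2u(x)}{r^2}\,dr.
\end{equation}
Our operators are $Lu(x)=L_{\mu_x}u(x)$, with no regularity of $\mu_x$ in $x$.
The uniform measure gives a multiple of $-(-\Delta)^{1/2}$.
The measures
\begin{equation}\label{class}
d\mu_x=a(x,\theta)\,d\theta,\qquad 0<\lambda\le a\le\Lambda,
\end{equation}
give the equations with bounded measurable coefficients of Ros-Oton and Serra \cite{RS17}, for the order $2s=1$.
Atomic measures give sums of one-dimensional half-Laplacians in directions that vary from point to point.

\vspace{2mm}

For second order operators $L=\sum a_{ij}\partial_{ij}$, the theory of equations with measurable coefficients rests on two estimates, valid when $u\le0$ on the (parabolic) boundary:
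\begin{itemize}
\item[(i)] If $Lu\ge-(\det a)^{1/n}f$, then $\sup u\le C\|f\|_{L^n}$ (Aleksandrov \cite{Ale66}).
\item[(ii)] If $\partial_tu-Lu\le(\det a)^{1/(n+1)}f$, then $\sup u\le C\|f\|_{L^{n+1}}$ (Krylov \cite{Kry76}).
\end{itemize}
Neither of them involves ellipticity constants.
Rough coefficients do have a cost:
\begin{itemize}
\item[(iii)] For the Laplacian any $p>n/2$ is admissible in (i).
For measurable coefficients the threshold depends on the ellipticity ratio, and tends to $n$ as the ratio degenerates; see \cite{CTW26}.
\end{itemize}

We prove here the counterparts of (i) and (ii) for the operators \eqref{op}, with the best possible exponents.
It turns out that the loss in (iii) does not occur at order one.

\subsection{Elliptic equations}

The role of $(\det a)^{1/n}$ is played by
\begin{equation}\label{det}
\DD(\mu)=\inf_{\det A=1}\int_{S^{n-1}}|A\theta|\,d\mu(\theta),
\end{equation}
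where $A$ ranges over real $n\times n$ matrices.
With $|A\theta|^2$ in place of $|A\theta|$, the infimum would be $n(\det a)^{1/n}$ for $a=\int\theta\otimes\theta\,d\mu$.
Since $A$ has a singular value not smaller than $1$, we have
\begin{equation}\label{det-lower}
\DD(\mu)\ge\min_{|e|=1}\int_{S^{n-1}}|e\cdot\theta|\,d\mu(\theta).
\end{equation}

\begin{defi}\label{def-sub}
Let $u$ be bounded and upper semicontinuous in $\R^n$.
We write $Lu\ge-f\DD$ in $\Omega$ if, whenever $\phi\in C^2_b(\R^n)$ and $u-\phi$ attains its maximum over $\R^n$ at $x\in\Omega$, there is a measure $\mu\neq0$ with
\[L_\mu\phi(x)\ge-f(x)\DD(\mu).\]
\end{defi}

This includes classical and viscosity solutions of $L_{\mu_x}u\ge-f\DD(\mu_x)$, as well as of the corresponding extremal inequalities.

For a function $f$ on a subset of $\R^N$, let
\[\omega_f(\tau)=\sup_{|E|\le\tau}\|f\|_{L^N(E)},\qquad [f]_N=\int_0^1\omega_f(\tau)\,\frac{d\tau}{\tau}.\]
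This is a norm, and H\"older's inequality gives $[f]_N\le\frac{Np}{p-N}\|f\|_{L^p}$ for $p>N$.
Our main result is the following.

\begin{thm}\label{thm-ell}
Let $n\ge1$, let $\Omega\subset B_1$ be open, and let $f\in C(\Omega)$ be nonnegative.
Assume that $Lu\ge-f\DD$ in $\Omega$, and that $u\le0$ in $\R^n\setminus\Omega$.
Then
\[\sup_\Omega u\le C\,[f]_n,\]
with $C$ depending only on $n$.
In particular,
\[\sup_\Omega u\le \frac{Cnp}{p-n}\,\|f\|_{L^p(\Omega)}\qquad\text{for every }p>n.\]
\end{thm}

The estimate fails for $p=n$ already for the half-Laplacian.
Both bounds in the theorem are attained up to constants as $p\downarrow n$; see Remark \ref{rem-sharp}.

The nonlocal ABP estimate of Caffarelli and Silvestre \cite{CS09} involves the maxima of $f$ over a family of cubes, and gives no bound in terms of an integral of $f$.
Guillen and Schwab \cite{GS12} proved a bound by $\|f\|_{L^\infty}^{1-s}\|f\|_{L^n}^{s}$ for the finite dimensional family of kernels $y^TA(x)y\,|y|^{-n-2-2s}$.
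For that family, Kitano \cite{Kit22} obtained bounds by an $L^p$ norm alone.
Guillen and Schwab asked whether an $L^p$ estimate holds for wider classes, a question motivated in part by stochastic homogenization \cite{Sch13}.
For general kernels comparable to that of the fractional Laplacian the answer is negative: Jiang and Xu \cite{JX26} recently constructed such an operator admitting no $L^p$ estimate for any finite $p$.
Thus some structure, like the homogeneity in \eqref{op}, is needed.
To our knowledge, the optimal exponent for \eqref{op} was unknown in dimensions $n\geq2$, even under \eqref{class}.

The obstruction singled out in \cite{GS12} is the lack of a nonlocal Monge--Amp\`ere operator having both a divergence and a non-divergence structure.
Our main observation is that, at order one, the \emph{complex} Monge--Amp\`ere operator can take its place.
Let $U(x+iy)$ be plurisubharmonic in $\CC^n$, with logarithmic growth, and let $v$ be its trace on $\R^n$.
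Then $U$ is subharmonic on the complexification of every real line.
Hence a single function lies below all the one-dimensional harmonic extensions of $v$, and formally
\[L_\theta v(x)\ge\pi\,\partial_\delta U(x+i\delta\theta)\big|_{\delta=0^+}\qquad\text{for all }\theta.\]
The right hand side is the support function of a convex body.
If the Monge--Amp\`ere measure of $U$ is $f^n\,dx$, carried by $\R^n\subset\CC^n$, then this body has volume $cf(x)^n$.
It follows that $L_\mu v\ge cf\DD(\mu)$ for all $\mu$ at once.
We carry this out with smooth approximations, so that the only deep result we use is Yau's theorem \cite{Yau78}.

Several ingredients have precedents.
Building barriers from an auxiliary real Monge--Amp\`ere equation is classical; see \cite{Kry76,Kry80}.
The density of the complex equilibrium measure of a real convex set was expressed as the volume of a convex body in \cite{BT86,Bar95,BLMR10}.
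Our barrier is also a relative of the polynomials with prescribed visibility used by Guth \cite{Gut10} for the multilinear Kakeya inequality.
Finally, the passage from exponential integrability to an $L^\infty$ bound is in the spirit of Ko{\l}odziej \cite{Kol98}.

\subsection{Parabolic equations}

We understand the inequality $\partial_tu-Lu\le f\DD^{n/(n+1)}$ as in Definition \ref{def-sub}.
Namely, at any point of the domain where $u-\phi$ attains its global maximum in space-time, we require $\partial_t\phi-L_\mu\phi\le f\DD(\mu)^{n/(n+1)}$ for some $\mu$.

\begin{thm}\label{thm-par}
Let $\Omega\subset B_1$ be open, let $Q=\Omega\times(-1,1]$, and let $f\in C(Q)$ be nonnegative.
Let $u$ be bounded and upper semicontinuous in $\R^n\times[-1,1]$, with $u\le0$ outside $Q$, and
\[\partial_tu-Lu\le f\,\DD^{\frac n{n+1}}\quad\text{in }Q.\]
Then $\sup_Qu\le C[f]_{n+1}$, with $C$ depending only on $n$.
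In particular, $\sup_Qu\le C(n,p)\|f\|_{L^p(Q)}$ for every $p>n+1$.
\end{thm}

The range is again optimal for the half-Laplacian.
Since our barriers are smooth and work for all $\mu$ simultaneously, they also give occupation estimates.

\begin{cor}\label{cor-kry}
Let $Z$ be the L\'evy process with generator $L_{\mu_0}$, where $\mu_0$ is not supported in a hyperplane.
Let $\sigma_t$ be a bounded predictable process of $n\times n$ matrices, let $X_t=x+\int_0^t\sigma_r\,dZ_r$, and let $T$ be the exit time of $X$ from $B_1$.
Then, for all Borel $f\ge0$,
\begin{align*}
\mathbb E\int_0^T|\det\sigma_t|^{\frac1n}f(X_t)\,dt&\le C\|f\|_{L^p(B_1)}&&\text{if }p>n,\\
\mathbb E\int_0^{T\wedge1}|\det\sigma_t|^{\frac1{n+1}}f(X_t,t)\,dt&\le C\|f\|_{L^p(B_1\times(0,1))}&&\text{if }p>n+1.
\end{align*}
Here $C$ depends only on $n$, $p$, and $\DD(\mu_0)$.
\end{cor}

For Brownian motion these are Krylov's estimates \cite{Kry80}.
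For one-dimensional stable processes of index larger than one, see \cite{Kur18}.

\subsection{Boundary regularity with measurable coefficients}

Let $M^+$ and $M^-$ be the extremal operators of the class \eqref{class}, and let $d(x)={\rm dist}(x,\R^n\setminus\Omega)$.
In \cite[Theorem 1.5]{RS17} it is shown that $u/d^s$ is H\"older continuous in $C^{1,\alpha}$ domains when the right hand side is bounded.
For $s=\frac12$ we can now determine how much integrability is needed.

\begin{thm}\label{thm-bdry}
Let $\Omega$ be a bounded $C^{1,\alpha}$ domain with $0\in\partial\Omega$, and let $f\in C(\overline{B_1})$ be nonnegative.
Let $u\in C(B_1)\cap L^\infty(\R^n)$ satisfy, in the viscosity sense,
\begin{equation}\label{pb}
M^+u\ge-f\quad\text{and}\quad M^-u\le f\quad\text{in }B_1\cap\Omega,\qquad u=0\quad\text{in }B_1\setminus\Omega.
\end{equation}
Then
\begin{align*}
\|u\|_{C^\gamma(B_{1/2})}&\le C\bigl(\|f\|_{L^p(B_1)}+\|u\|_{L^\infty(\R^n)}\bigr)&&\text{if }p>n,\\
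\|u/d^{1/2}\|_{C^\gamma(\overline\Omega\cap B_{1/2})}&\le C\bigl(\|f\|_{L^p(B_1)}+\|u\|_{L^\infty(\R^n)}\bigr)&&\text{if }p>2n,
\end{align*}
where $\gamma>0$ and $C$ depend only on $n$, $p$, $\Omega$, $\lambda$, and $\Lambda$.
\end{thm}

Both thresholds are those of the half-Laplacian in a ball.

The method is specific to order one, and we do not obtain the optimal exponent for other orders $2s$.
The exponent of the fractional Laplacian is $n/2s$, and Remark \ref{rem-other} shows that for $2s>1$ one needs $p\ge n$.
So order one is the largest order at which arbitrary coefficients can cost nothing.
It is natural to ask whether the threshold is always $\max\{n,n/2s\}$.

\vspace{4mm}

The rest of the paper goes as follows.
Sections \ref{sec-ell} and \ref{sec-par} contain the construction of the elliptic and parabolic barriers.
In Section \ref{sec-max} we make them bounded, and prove Theorems \ref{thm-ell} and \ref{thm-par} and Corollary \ref{cor-kry}.
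Theorem \ref{thm-bdry} is proved in Section \ref{sec-bdry}.
In Sections \ref{sec-ell}--\ref{sec-max}, the constants $c,C>0$ depend only on $n$ unless we say otherwise.

\section{Barriers: elliptic equations}
\label{sec-ell}

The goal of this section is the following barrier.
At this stage we control it from below only in an integral sense.

\begin{prop}\label{prop-ell}
Let $g\in C(\overline{B_2})$ be nonnegative, with $\|g\|_{L^n(B_2)}\le1$.
Then there is $v\in C^\infty(\R^n)$, bounded below, such that
\begin{equation}\label{v-size}
v\le\log(2+|x|)\quad\text{in }\R^n,\qquad\int_{B_2}e^{-v/2}\,dx\le C,
\end{equation}
and, for every $\mu$,
\begin{equation}\label{v-eq}
L_\mu v\ge c\,g\,\DD(\mu)-|\mu|\quad\text{in }\overline{B_2}.
\end{equation}
\end{prop}

We write $z=x+iy\in\CC^n$, and denote by $H(U)=(\partial_{z_j}\partial_{\bar z_k}U)$ the complex Hessian.
Let
\[\Phi(z)=\tfrac12\log(1+|z|^2),\qquad J=\det H(\Phi)=2^{-n}(1+|z|^2)^{-n-1},\qquad V=\int_{\CC^n}J.\]
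Thus $\Phi$ is a potential for the Fubini--Study form $\omega$ on $\CP^n\supset\CC^n$.
We call $U$ \emph{admissible} if $U\in C^2(\CC^n)$, $H(U)\ge0$, and $U-\Phi$ is bounded.

Let $\mathcal H$ be the set of $\varphi\in C^\infty(\CP^n)$ with $\omega+i\partial\bar\partial\varphi>0$.
If $\varphi\in\mathcal H$, then $\Phi+\varphi$ is admissible, and $\det H(\Phi+\varphi)/J$ extends to a smooth positive function on $\CP^n$.
We use Yau's theorem in the following form.

\begin{thm}[{\cite[Theorems 1 and 4]{Yau78}}]\label{thm-yau}
Let $\Psi\in C^\infty(\CP^n\times\R)$ be positive, and nondecreasing in the last variable.
Assume that $\int_{\CC^n}\Psi(z,\psi(z))J=V$ for some $\psi\in C^\infty(\CP^n)$.
Then there is $\varphi\in\mathcal H$ with $\det H(\Phi+\varphi)=\Psi(z,\varphi)J$.
\end{thm}

We need two lemmas.
The first one is a standard integrability property, which holds also on the real subspace.

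\begin{lem}\label{lem-exp}
Let $U$ be admissible, with $-C_0\le\sup(U-\Phi)\le0$.
Then, for all $x\in\R^n$ and $|y|\le1$,
\[\int_{B_3(x)}e^{-U(x'+iy)/2}\,dx'\le C(2+|x|)^{2n},\qquad\int_{B_3(x)}|U(x'+iy)|\,dx'\le C\log(2+|x|),\]
with $C$ depending only on $n$ and $C_0$.
\end{lem}

\begin{proof}
Consider first an admissible function $w$ of one complex variable.
By Jensen's formula, $\nu=\Delta w/2\pi$ is a probability measure.
Moreover,
\[w(\zeta)=c_w+\int\log\frac{|\zeta-\zeta'|}{\sqrt{1+|\zeta'|^2}}\,d\nu(\zeta')\]
for a constant $c_w$.
Indeed, the integrand is at most $\frac12\log(1+|\zeta|^2)$, so the difference between $w$ and the integral is harmonic and bounded below.
The same bound gives $c_w\ge w(\zeta_0)-C$ whenever $|\zeta_0|\le2$.
Hence, by Jensen's inequality,
\begin{equation}\label{one-var}
\int_\R\frac{e^{-w(r)/2}}{1+r^2}\,dr\le e^{-c_w/2}\sup_{\zeta'\in\CC}\int_\R\frac{(1+|\zeta'|^2)^{1/4}}{|r-\zeta'|^{1/2}}\,\frac{dr}{1+r^2}\le Ce^{-w(\zeta_0)/2}.
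\end{equation}

Let now $z_0$ be a maximum point of $U$ in $\{|z|\le1\}$.
The maximum principle on complex lines through the origin gives $U\le U(z_0)+\log^+|z|\le U(z_0)+\Phi$.
Thus $U(z_0)\ge-C_0$.
We apply \eqref{one-var} to $U(\,\cdot+iy)$ in each variable in turn, starting from the point $z_0-iy$, and get
\[\int_{\R^n}e^{-U(x'+iy)/2}\prod_{j=1}^n\frac{1}{1+(x_j')^2}\,dx'\le Ce^{-U(z_0)/2}\le C.\]
This gives the first bound.
By Jensen's inequality, the mean of $U(\,\cdot+iy)$ over $B_3(x)$ is then at least $-C\log(2+|x|)$.
Since $U\le\Phi$, the second bound follows.
\end{proof}

The second lemma is the heart of the paper.
It turns Monge--Amp\`ere mass near $\R^n$ into a lower bound for every $L_\mu$.

\begin{lem}\label{lem-trace}
Let $U$ be admissible, let $v=U|_{\R^n}$, and assume that
\begin{equation}\label{M}
|U(x+iy)|+|D_x^2U(x+iy)|\le M\log(2+|x|)\qquad\text{for }x\in\R^n,\ |y|\le1.
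\end{equation}
Let $x\in\overline{B_2}$ and $0<\eps<\frac14$.
Then
\begin{equation}\label{lip}
|U(x+iy)-v(x)|\le CM\eps\qquad\text{for }|y|\le\eps,
\end{equation}
and, for every $\mu$,
\begin{equation}\label{trace}
L_\mu v(x)\ge c\left(\int_{B_\eps}\det H(U)(x+iy)\,dy\right)^{1/n}\DD(\mu)-CM\sqrt\eps\,|\mu|.
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1.}
Let $\Gamma(y)=U(x+iy)+M|y|^2$ for $|y|\le1$, and write $H=H(U)(x+iy)$.
Since $\log4<2$, \eqref{M} gives
\[D^2\Gamma>D_y^2U+D_x^2U=2\,(H+\overline H)\ge0.\]
Hence $\Gamma$ is strictly convex, and Minkowski's determinant inequality gives $\det D^2\Gamma\ge4^n\det H$.
The compact set $S=\nabla\Gamma(\overline{B_\eps})$ therefore has positive measure, and
\begin{equation}\label{vol}
|S|=\int_{B_\eps}\det D^2\Gamma\,dy\ge\int_{B_\eps}\det H(U)(x+iy)\,dy.
\end{equation}

As $\Gamma$ is convex and $|\Gamma|\le3M$ in $B_1$, we have $|\nabla\Gamma|\le12M$ in $B_{1/2}$.
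This proves \eqref{lip}.
Let $\delta=\sqrt\eps$, $\theta\in S^{n-1}$, and $\xi=\nabla\Gamma(y_0)$ with $|y_0|\le\eps$.
By convexity,
\[\Gamma(\delta\theta)\ge\Gamma(y_0)+\xi\cdot(\delta\theta-y_0)\ge\Gamma(0)+\delta\,\xi\cdot\theta-24M\eps.\]
That is,
\begin{equation}\label{from-below}
U(x+i\delta\theta)-v(x)\ge\delta\,\xi\cdot\theta-25M\delta^2\qquad\text{for all }\xi\in S.
\end{equation}

\emph{Step 2.}
The function $\zeta\mapsto U(x+\zeta\theta)$ is subharmonic in the upper half-plane, where it differs from $\log|\zeta+i|$ by a bounded function.
So it lies below the Poisson integral of its boundary values.
With $w(r)=v(x+r\theta)+v(x-r\theta)-2v(x)$, this means
\[U(x+i\delta\theta)-v(x)\le\frac\delta\pi\int_0^\infty\frac{w(r)}{\delta^2+r^2}\,dr.\]
By \eqref{M} we have $|w(r)|\le CMr^2$ for all $r>0$, and so
\[\left|L_\theta v(x)-\int_0^\infty\frac{w(r)}{\delta^2+r^2}\,dr\right|\le CM\int_0^\infty\frac{\delta^2}{\delta^2+r^2}\,dr\le CM\delta.\]
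We combine these two bounds with \eqref{from-below}, and use that $L_{-\theta}=L_\theta$.
The result is
\begin{equation}\label{support}
L_\theta v(x)\ge\pi\max_{\xi\in S}|\xi\cdot\theta|-CM\sqrt\eps\qquad\text{for all }\theta\in S^{n-1}.
\end{equation}

\emph{Step 3.}
The maximum in \eqref{support} is the support function of the convex hull $S'$ of $S\cup(-S)$.
By John's lemma, there is a positive symmetric matrix $A$ with $A\overline{B_1}\subset S'\subset\sqrt n\,A\overline{B_1}$.
Then $\det A\ge c|S|$, and by the definition \eqref{det},
\[\int\max_{\xi\in S}|\xi\cdot\theta|\,d\mu(\theta)\ge\int|A\theta|\,d\mu(\theta)\ge(\det A)^{1/n}\DD(\mu)\ge c|S|^{1/n}\DD(\mu).\]
Now \eqref{trace} follows from \eqref{vol} and \eqref{support}.
\end{proof}

With these lemmas at hand, we construct the barrier.

\begin{proof}[Proof of Proposition \ref{prop-ell}]
Take a nonnegative $G\in C_c^\infty(\R^n)$ with $\|G\|_{L^n}\le2$ and $G>g$ in $\overline{B_2}$.
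Fix a mollifier $\eta\in C_c^\infty(B_1)$, with support so small that $\eta*G\ge g$ in $\overline{B_2}$.
Given $\eps\in(0,\frac14)$, let $\kappa\in C_c^\infty(B_\eps)$ be nonnegative with integral one, and set
\[F(x+iy)=J(x+iy)+G(x)^n\kappa(y).\]
Then $F/J$ is smooth and positive on $\CP^n$, and $\int F\le V+2^n$.
By Theorem \ref{thm-yau}, there is $\varphi\in\mathcal H$ such that $U=\Phi+\varphi$ solves
\[\det H(U)=\frac{V}{\int F}\,F\ge c\,G(x)^n\kappa(y).\]
Adding a constant, we may assume that $\max\varphi=0$.

We mollify in the real variables only:
\[\widetilde U(z)=\int_{\R^n}U(z-x')\,\eta(x')\,dx',\qquad v=\widetilde U|_{\R^n}.\]
The function $\widetilde U$ is admissible, and $\min\varphi\le v\le\log(2+|x|)$.
The integral bound in \eqref{v-size} follows from Lemma \ref{lem-exp} and Jensen's inequality.
Lemma \ref{lem-exp} also shows that $\widetilde U$ satisfies \eqref{M}, with a constant $M$ that depends on $\eta$ but \emph{not on} $\eps$.

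Since $\det^{1/n}$ is concave on nonnegative Hermitian matrices,
\[\det H(\widetilde U)(x+iy)\ge c\,(\eta*G)(x)^n\,\kappa(y)\ge c\,g(x)^n\kappa(y)\qquad\text{for }x\in\overline{B_2}.\]
Thus Lemma \ref{lem-trace} gives $L_\mu v\ge cg\DD(\mu)-CM\sqrt\eps\,|\mu|$ in $\overline{B_2}$.
Choosing $\eps$ small, we get \eqref{v-eq}.
\end{proof}

\section{Barriers: parabolic equations}
\label{sec-par}

In this section $N=n+1$ and $Q_r=B_r\times(-r,r)$.

\begin{prop}\label{prop-par}
Let $g\in C(\overline{Q_2})$ be nonnegative, with $\|g\|_{L^N(Q_2)}\le1$.
Then there is $v\in C^\infty(\R^n\times[-2,2])$, bounded below, such that
\[v\le\log(2+|x|),\qquad\int_{Q_2}e^{-v/2}\,dx\,dt\le C,\]
and, for every $\mu$,
\[L_\mu v-\partial_tv\ge c\,g\,\DD(\mu)^{n/N}-1-|\mu|\quad\text{in }\overline{Q_2}.\]
\end{prop}

The auxiliary equation is now $-\partial_tU\det H(U)=F$.
This is the complex version of the equation in \cite{Kry76}, and it appears in K\"ahler geometry in \cite{CC22}.
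We discretize it in time, and each step is solved by the next lemma.

\begin{lem}\label{lem-step}
Let $\psi\in\mathcal H$ and $h>0$, and let $F\ge J$ with $F-J\in C_c^\infty(\CC^n)$.
Then there is $\varphi\in\mathcal H$ such that
\[q:=\frac{\psi-\varphi}h>0\qquad\text{and}\qquad q\,\det H(\Phi+\varphi)=F.\]
\end{lem}

\begin{proof}
Fix $\delta\in(0,1)$ with $\max_{\CP^n}\det H(\Phi+\psi)/J<1/\delta$.
Let $\beta\in C^\infty(\R)$ be positive and nonincreasing, with $\beta(r)=1/r$ for $r\ge\delta$.
The function
\[\Psi(z,r)=\frac{F(z)}{J(z)}\,\beta\Bigl(\frac{\psi(z)-r}h\Bigr)\]
is nondecreasing in $r$, and $\int\Psi(z,\psi-h\bar q)J=V$ for the constant $\bar q=V^{-1}\int F\ge1$.
By Theorem \ref{thm-yau}, there is $\varphi\in\mathcal H$ with $\det H(\Phi+\varphi)=F\beta(q)$.

At a minimum point of $q$ on $\CP^n$ we have $\omega+i\partial\bar\partial\varphi\le\omega+i\partial\bar\partial\psi$.
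Since $F\ge J$, this gives $\beta(\min q)<1/\delta$.
Hence $q>\delta$ and $\beta(q)=1/q$ everywhere.
\end{proof}

To control the solutions we use the Aubin--Mabuchi energy $\mathcal E:\mathcal H\to\R$; see \cite[Chapter 10]{GZ17}.
It is concave, $\mathcal E(0)=0$, and its differential at $\varphi$ is the probability measure $V^{-1}\det H(\Phi+\varphi)$.
In other words,
\begin{equation}\label{energy}
\mathcal E(\psi)-\mathcal E(\varphi)\le\frac1V\int_{\CC^n}(\psi-\varphi)\det H(\Phi+\varphi)\qquad\text{for }\varphi,\psi\in\mathcal H.
\end{equation}
Taking $\varphi=0$, we see in particular that $\mathcal E(\psi)\le\max\psi$.

\begin{proof}[Proof of Proposition \ref{prop-par}]
\emph{Step 1.}
Take a nonnegative $G\in C_c^\infty(\R^N)$ with $\|G\|_{L^N}\le2$ and $G>g$ in $\overline{Q_2}$.
Fix a mollifier $\eta\in C_c^\infty(Q_1)$ with $\eta*G>g$ in $\overline{Q_2}$.

Let $h=8/m$ and $t_k=-4+kh$, for $0\le k\le m$.
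For $t\in(t_{k-1},t_k]$, set
\[\tau(t)=\frac{t-t_{k-1}}h,\qquad G_h(x,t)=\tau(t)\,G(x,t_k).\]
As $m\to\infty$, we have $\eta*G_h\to\frac12\eta*G$ uniformly in $\overline{Q_2}$.
So we can fix $m$ such that
\begin{equation}\label{choice-m}
\eta*G_h\ge\frac g2\quad\text{in }\overline{Q_2},\qquad h\sum_{k=1}^m\int_{\R^n}G(x,t_k)^N\,dx\le2^N+1.
\end{equation}

Let $\eps$ and $\kappa$ be as in the proof of Proposition \ref{prop-ell}, and let $F_k=J+G(x,t_k)^N\kappa(y)$.
Starting from $\varphi_0=0$, Lemma \ref{lem-step} gives $\varphi_0>\varphi_1>\dots>\varphi_m$ in $\mathcal H$ with
\[(\varphi_{k-1}-\varphi_k)\det H(\Phi+\varphi_k)=hF_k.\]
By \eqref{energy}, $\mathcal E(\varphi_{k-1})-\mathcal E(\varphi_k)\le hV^{-1}\int F_k$.
Summing in $k$ and using \eqref{choice-m}, we find
\[\max\varphi_m\ge\mathcal E(\varphi_m)\ge-C.\]

For $t\in(t_{k-1},t_k]$, define $U(\cdot,t)=\Phi+(1-\tau)\varphi_{k-1}+\tau\varphi_k$.
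Each $U(\cdot,t)$ is admissible and satisfies the hypothesis of Lemma \ref{lem-exp}, with $C_0$ depending only on $n$.
Moreover $\partial_tU<0$ and $H(U)\ge\tau H(\Phi+\varphi_k)$.
Therefore
\begin{equation}\label{disc}
\bigl(-\partial_tU\,\det H(U)\bigr)^{1/N}\ge(\tau^nF_k)^{1/N}\ge G_h(x,t)\,\kappa(y)^{1/N}.
\end{equation}

\emph{Step 2.}
For $|t|\le3$, let $\widetilde U=\eta*U$, the convolution being taken in $(x,t)$, and let $v=\widetilde U|_{y=0}$.
As before, $v$ is bounded below and satisfies the two size bounds.
By Lemma \ref{lem-exp},
\[|\widetilde U|+|D_x^2\widetilde U|+|\partial_t^2\widetilde U|\le M\log(2+|x|)\qquad\text{for }|y|\le1,\ |t|\le3,\]
with $M$ independent of $\eps$.

The function $(q,H)\mapsto(q\det H)^{1/N}$ is concave for $q\ge0$ and $H\ge0$, since it is $\det^{1/N}$ of a block diagonal matrix.
Hence \eqref{choice-m} and \eqref{disc} give
\begin{equation}\label{moll}
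-\partial_t\widetilde U\,\det H(\widetilde U)\ge\bigl(g(x,t)/2\bigr)^N\kappa(y)\qquad\text{for }(x,t)\in\overline{Q_2}.
\end{equation}

\emph{Step 3.}
Fix $x\in\overline{B_2}$ and $|y|\le\eps$, and let $e(t)=\widetilde U(x+iy,t)-v(x,t)$.
On $[-3,3]$ we have $|e''|\le CM$, and $|e|\le CM\eps$ by \eqref{lip}.
Taylor's formula with step $\sqrt\eps$ then gives $|e'|\le C_1M\sqrt\eps$ on $[-2,2]$.

At a point $(x,t)\in\overline{Q_2}$, set
\[q^*=-\partial_tv+C_1M\sqrt\eps,\qquad I=\int_{B_\eps}\det H(\widetilde U)(x+iy,t)\,dy.\]
We have just seen that $0\le-\partial_t\widetilde U(x+iy,t)\le q^*$ for $|y|\le\eps$.
Integrating \eqref{moll} in $y$, we get $q^*I\ge(g/2)^N$.
By \eqref{trace} and Young's inequality,
\[L_\mu v-\partial_tv+CM\sqrt\eps\,(1+|\mu|)\ge q^*+cI^{1/n}\DD(\mu)\ge c\,(q^*I)^{1/N}\DD(\mu)^{n/N}\ge c\,g\,\DD(\mu)^{n/N}.\]
It only remains to choose $\eps$ small.
\end{proof}

\section{Maximum principles}
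\label{sec-max}

From now on the two cases are treated together.
In the elliptic case we set $N=n$, $b=0$, $Q_r=B_r$, and nothing depends on $t$.
In the parabolic case $N=n+1$, $b=1$, and $Q_r=B_r\times(-r,r)$.
In both cases we write
\[P_\mu=L_\mu-b\,\partial_t.\]
All our results will follow from the next statement.

\begin{prop}\label{prop-W}
Let $f\in C(\overline{Q_1})$ be nonnegative, and let $K>[f]_N$.
Then there is a smooth function $W$ with bounded derivatives, defined in $\R^n$ (respectively, in $\R^n\times[-1,1]$), such that $0\le W\le CK$ and, for every $\mu$,
\[P_\mu W\le-f\,\DD(\mu)^{n/N}-K(b+|\mu|)\quad\text{in }\overline{Q_1}.\]
\end{prop}

Fix $\zeta\in C_c^\infty(B_4)$, with $0\le\zeta\le1$ and $\zeta=1$ in $B_3$.
In $\overline{B_2}$ we have $L_\theta\zeta\le-2\int_6^\infty r^{-2}dr=-\frac13$.
Thus $\Theta=3\zeta+b(t+2)$ satisfies $0\le\Theta\le7$ for $|t|\le2$, and
\begin{equation}\label{Theta}
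P_\mu\Theta\le-(b+|\mu|)\quad\text{in }\overline{Q_2}.
\end{equation}

We first truncate the barriers of the previous sections, at the price of an exponentially small exceptional set.

\begin{lem}\label{lem-trunc}
Let $g\in C(\overline{Q_2})$ be nonnegative, and let $T\ge1$.
Then there are a compact set $E\subset\overline{Q_2}$ and a smooth function $w$, independent of $x$ for $|x|\ge4$, such that
\[|E|\le Ce^{-T/2},\qquad 0\le w\le CT\|g\|_{L^N(Q_2)},\]
and, for every $\mu$,
\[P_\mu w\le-g\,(1-\mathbf 1_E)\,\DD(\mu)^{n/N}\quad\text{in }\overline{Q_2}.\]
\end{lem}

\begin{proof}
We may assume that $\|g\|_{L^N}=1$.
Let $v$ be given by Proposition \ref{prop-ell} or \ref{prop-par}, and let $E=\{v\le-T\}\cap\overline{Q_2}$.
Chebyshev's inequality gives $|E|\le Ce^{-T/2}$.

Let $\chi\in C^\infty(\R)$ be convex and nondecreasing, with $\chi(r)=r$ for $r\ge-T$ and $\chi\ge-T-1$.
Then $0\le\chi'\le1$, and by convexity
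\[P_\mu\chi(v)\ge\chi'(v)\,P_\mu v\ge c\,g\,(1-\mathbf 1_E)\,\DD(\mu)^{n/N}-(b+|\mu|)\quad\text{in }\overline{Q_2}.\]
The function $(1-\zeta)\chi(v)$ vanishes for $x\in B_3$, and it is at most $\log(2+|x|)$.
Hence $P_\mu(\zeta\chi(v))\ge P_\mu\chi(v)-C|\mu|$ in $\overline{Q_2}$.
Also, $-T-1\le\zeta\chi(v)\le2$.
In view of \eqref{Theta}, the function
\[w=c^{-1}\bigl(2-\zeta\chi(v)+(C+1)\Theta\bigr)\]
has the required properties.
\end{proof}

We next repeat the construction on the exceptional set.

\begin{proof}[Proof of Proposition \ref{prop-W}]
Take a nonnegative $g_0\in C(\overline{Q_2})$, with $g_0>f$ in $\overline{Q_1}$ and $[g_0]_N\le K$.
This is possible because $[\,\cdot\,]_N$ is a norm bounded by the $L^{2N}$ norm.
Notice that $\|g_0\|_{L^N}\le C\omega_{g_0}(1/2)\le CK$.
Let $\tau_k=\exp(-2^k)$.

Given $g_k$, apply Lemma \ref{lem-trunc} to it with $T=C2^k$, where $C$ is so large that the exceptional set $E_k$ has measure less than $\tau_{k+1}$.
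Call $w_k$ the resulting function.
Then choose $g_{k+1}\in C(\overline{Q_2})$ with
\[g_k\mathbf 1_{E_k}\le g_{k+1}\le g_k,\qquad|\{g_{k+1}>0\}|\le\tau_{k+1}.\]
By construction,
\begin{equation}\label{tele}
P_\mu w_k\le-(g_k-g_{k+1})\,\DD(\mu)^{n/N}\quad\text{in }\overline{Q_2}.
\end{equation}
For $k\ge1$ we have $\|g_k\|_{L^N}\le\omega_{g_0}(\tau_k)$ and $\int_{\tau_k}^{\tau_{k-1}}d\tau/\tau=2^{k-1}$.
Since $\omega_{g_0}$ is nondecreasing,
\begin{equation}\label{sum}
\sum_{k\ge0}\sup w_k\le C\|g_0\|_{L^N}+C\sum_{k\ge1}2^k\omega_{g_0}(\tau_k)\le CK.
\end{equation}

Fix a mollifier $\eta\in C_c^\infty(Q_1)$ with $\eta*g_0>f$ in $\overline{Q_1}$.
As $g_m\to0$ in $L^1$, there is $m$ such that $\eta*(g_0-g_m)\ge f$ in $\overline{Q_1}$.
By \eqref{Theta}, \eqref{tele}, and \eqref{sum}, we can take
\[W=\eta*(w_0+\dots+w_{m-1})+K\Theta.\qedhere\]
\end{proof}

The main theorems follow by comparison.

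\begin{proof}[Proof of Theorems \ref{thm-ell} and \ref{thm-par}]
Let $K>[f]_N$ and $\delta>0$.
The set $\Sigma=\{u\ge\delta\}$ is a compact subset of $\Omega$ (respectively, of $Q$).
Multiplying $f$ by a cutoff, we get a nonnegative $f_0\in C(\overline{Q_1})$ with $f_0=f$ on $\Sigma$ and $[f_0]_N<K$.
Let $W$ be the function given by Proposition \ref{prop-W} for $f_0$.

Suppose that $\sup(u-W)>\delta$.
Since $W\ge0$, the supremum is attained at a point of $\Sigma$.
At this point $P_\mu W\ge-f\DD(\mu)^{n/N}$ for some $\mu$ with $b+|\mu|>0$, and this contradicts Proposition \ref{prop-W}.
Thus $u\le W+\delta\le CK+\delta$.
We conclude by letting $\delta\downarrow0$ and $K\downarrow[f]_N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-kry}]
Let $\mu_t$ be the image of the measure $|\sigma_t\theta|\,d\mu_0(\theta)$ under the map $\theta\mapsto\sigma_t\theta/|\sigma_t\theta|$.
Then
\[\DD(\mu_t)=\inf_{\det A=1}\int|A\sigma_t\theta|\,d\mu_0\ge|\det\sigma_t|^{1/n}\DD(\mu_0),\]
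and $\DD(\mu_0)>0$ by \eqref{det-lower}.
Let $f$ be continuous, and let $W$ be its elliptic barrier.
By It\^o's formula, $W(X_t)-\int_0^tL_{\mu_r}W(X_r)\,dr$ is a martingale.
Stopping it at $T\wedge t$ and letting $t\to\infty$, we get
\[\mathbb E\int_0^T\DD(\mu_t)f(X_t)\,dt\le\sup W.\]
This is the first estimate for continuous $f$.
For the second one, apply It\^o's formula to $W(X_t,-t)$, where $W$ is the parabolic barrier for $f(x,|t|)$.
These bounds say that the two occupation measures have densities in $L^{p/(p-1)}$, so they extend to Borel functions.
\end{proof}

\begin{rem}[Optimality]\label{rem-sharp}
Consider first the half-Laplacian in a ball.
Its Green function is comparable to $|x|^{1-n}$ near the pole (to $|\log|x||$ if $n=1$), so it is not in $L^{n/(n-1)}$.
Its heat kernel is comparable to $t^{-n}$ for $|x|\le t\ll1$, so it is not in $L^{(n+1)/n}$.
The kernel that gives $u/d^{1/2}$ at a boundary point $z$ is comparable to $d(x)^{1/2}|x-z|^{-n}$, which is not in $L^{2n/(2n-1)}$.
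By duality, none of the ranges of $p$ in Section 1 can be enlarged.

Next, let $R=(\eps^2+|x|^2)^{1/2}$ with $\eps<\frac12$, let $u=(-\log R)_+$, and let $\Omega=\{R<1\}$.
At $x\in\Omega$, take an orthonormal basis $e_1,\dots,e_n$ with $x\in\R e_1$.
The harmonic extension of $\frac12\log(\ell^2+r^2)$ is $\log|\zeta+i\ell|$, and therefore
\[L_{e_j}u(x)\ge-a_j,\qquad a_1=\pi\eps R^{-2},\quad a_2=\dots=a_n=\pi R^{-1}.\]
Let $\mu_x=\sum_ja_j^{-1}\delta_{e_j}$ and $f=(a_1\cdots a_n)^{1/n}$.
The inequality of the means and Hadamard's inequality give $\DD(\mu_x)\ge n/f$.
So $Lu\ge-n\ge-f\DD$ in $\Omega$.
Here $\|f\|_{L^n}\le C$ and $f\le\pi/\eps$, whence
\[[f]_n\le C|\log\eps|=Cu(0),\qquad\|f\|_{L^p}\le C\eps^{n/p-1}.\]
Thus the first bound in Theorem \ref{thm-ell} is attained up to a constant.
Taking $|\log\eps|=1/(p-n)$, so is the second one as $p\downarrow n$.
\end{rem}

\begin{rem}[Other orders]\label{rem-other}
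Let $\frac12<s<1$, and replace $r^2$ by $r^{1+2s}$ in \eqref{op} and $|A\theta|$ by $|A\theta|^{2s}$ in \eqref{det}.
On the line, $(\ell^2+r^2)^{s-1/2}$ is mapped to $c_s\ell^{2s}(\ell^2+r^2)^{-s-1/2}$, with $c_s>0$.
The previous computation then shows that $u=(1-R^{2s-1})_+$ satisfies $Lu\ge-f\DD$ in $\{R<1\}$, with $f=c_sR^{-1}(\eps/R)^{2s/n}$.
As $\eps\to0$ we have $u(0)\to1$, while $\|f\|_{L^p(B_1)}\to0$ for every $p<n$.
\end{rem}

\section{Regularity in $C^{1,\alpha}$ domains}
\label{sec-bdry}

This section is devoted to Theorem \ref{thm-bdry}.
Constants may now depend on $n$, $p$, $\Omega$, $\lambda$, and $\Lambda$.

We normalize so that $\|f\|_{L^p(B_1)}+\|u\|_{L^\infty(\R^n)}\le1$.
We also multiply $u$ by a cutoff in $C_c^\infty(B_1)$ that equals one in $B_{7/8}$.
Then $u$ is uniformly continuous and vanishes outside $\Omega$.
After adding a constant to $f$, the inequalities in \eqref{pb} still hold in $\Omega\cap B_{3/4}$.

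We will use the known estimates for the homogeneous problem, which hold after decreasing $\alpha\in(0,\frac12)$ if necessary.
Let $r\le1$, and let $h\in C_b(\R^n)$ vanish outside $\Omega$ and satisfy
\[M^-h\le0\le M^+h\quad\text{in }\Omega\cap B_r(z),\qquad|h|\le AR^{1/2}\quad\text{in }B_{Rr}(z)\ \text{ for all }R\ge1.\]
If $B_r(z)\subset\Omega$, then by \cite[Theorem 12.1]{CS09}
\begin{equation}\label{int}
[h]_{C^\alpha(B_{r/4}(z))}\le CAr^{-\alpha}.
\end{equation}
If $z\in\partial\Omega$, then by \cite[Theorem 1.5]{RS17}
\begin{equation}\label{bd}
\|h/d^{1/2}\|_{L^\infty(\Omega\cap B_{r/4}(z))}+r^\alpha[h/d^{1/2}]_{C^\alpha(\Omega\cap B_{r/4}(z))}\le CAr^{-1/2}.
\end{equation}
To obtain these forms, rescale to $r=1$ and cut $h$ off outside the unit ball.
This changes $M^\pm h$ by at most $CA$ in the ball of radius $\frac12$.
The constant in \eqref{bd} depends on the domain only through the $C^{1,\alpha}$ bounds of its charts \cite[Remark 2.2 and Proposition 3.6]{RS17}, so it is uniform in $r$.

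The maximum principle enters through the following approximation lemma.

\begin{lem}\label{lem-approx}
Let $p>n$ and $B_r(z)\subset B_{3/4}$.
Then there is $h\in C_b(\R^n)$, vanishing outside $\Omega$, such that
\[M^-h\le0\le M^+h\quad\text{in }\Omega\cap B_r(z),\qquad\|u-h\|_{L^\infty(\R^n)}\le Cr^{1-n/p}.\]
\end{lem}

\begin{proof}
By \eqref{det-lower}, $\DD(\mu)\ge c$ in the class \eqref{class}.
So Proposition \ref{prop-W}, rescaled, gives a smooth $W$ with $0\le W\le Cr^{1-n/p}$ and $M^+W\le-f$ in $B_r(z)$.

Let $\phi$ be the supersolution of \cite[Lemma 2.8]{RS17}, whose construction is the same for all operators of the class.
It is $C^2$ in $\Omega$, is comparable to $d^{1/2}$ in $\R^n$, and satisfies $M^+\phi\le-1$ in $\{0<d\le\rho_0\}$.
Take $k\ge\sup f$ so large that $k\phi>W$ in $\{d\ge\rho_0\}$, and set
\[\underline u=u-\min\{W,k\phi\},\qquad\overline u=u+\min\{W,k\phi\}.\]
These functions are uniformly continuous and vanish outside $\Omega$.
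If $\psi$ touches $\underline u$ from above at $x\in\Omega\cap B_r(z)$, then either $\psi+W$ touches $u$ from above at $x$, or $\psi+k\phi$ does and $d(x)<\rho_0$.
In both cases $M^+\psi(x)\ge0$, by subadditivity.
Thus $M^+\underline u\ge0$ in $\Omega\cap B_r(z)$, and in the same way $M^-\overline u\le0$ there.

Let $h$ be a continuous viscosity solution of the double obstacle problem
\[\underline u\le h\le\overline u,\qquad(-\Delta)^{1/2}h\le0\ \text{ in }\{h>\underline u\},\qquad(-\Delta)^{1/2}h\ge0\ \text{ in }\{h<\overline u\}.\]
To construct it, let $p_\delta$ be the kernel of $e^{-\delta(-\Delta)^{1/2}}$.
The map
\[h\mapsto\max\bigl\{\underline u,\,\min\{\overline u,\,(1-\delta^2)\,p_\delta*h\}\bigr\}\]
is a contraction of $C_b(\R^n)$, and it preserves any common modulus of continuity of $\underline u$ and $\overline u$.
Its fixed points therefore converge uniformly along a sequence $\delta\to0$.
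The scheme is monotone and consistent, so the limit solves the problem, as in \cite{BS91}.

A multiple of $-(-\Delta)^{1/2}$ belongs to the class \eqref{class}, so $M^+h\ge0$ in $\{h>\underline u\}$.
At a point where $h=\underline u$, any function touching $h$ from above also touches $\underline u$ from above.
Hence $M^+h\ge0$ in all of $\Omega\cap B_r(z)$, and likewise $M^-h\le0$.
Finally, $|u-h|\le W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-bdry}]
\emph{Step 1.}
Let $p>n$, $x_0\in\Omega\cap B_{1/2}$, $\rho>0$ small, and $r=\sqrt\rho$.
If $d(x_0)>r/8$, apply Lemma \ref{lem-approx} and \eqref{int} in $B_{r/8}(x_0)$.
Otherwise, apply Lemma \ref{lem-approx} and \eqref{bd} in $B_r(z)$, where $z\in\partial\Omega$ is a closest point to $x_0$.
In both cases we can take $A=C$, and we get $\osc_{B_\rho(x_0)}h\le C(\rho/r)^\alpha$.
So
\[\osc_{B_\rho(x_0)}u\le C\rho^{\alpha/2}+C\rho^{(1-n/p)/2},\]
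which proves the first estimate.

\vspace{2mm}

\emph{Step 2.}
From now on $p>2n$, that is, $1-n/p>\frac12$.
Let $\eps\in(0,\frac12)$ and $z\in\partial\Omega\cap B_{2/3}$.
We claim that
\begin{equation}\label{growth}
|u(x)|\le C_\eps|x-z|^{1/2-\eps}\quad\text{in }\R^n.
\end{equation}
Define
\[m(r)=r^{\eps-1/2}\|u\|_{L^\infty(B_r(z))},\qquad m^*(r)=\sup_{r'\ge r}m(r')<\infty.\]
For $r\le\frac1{16}$, let $h$ be given by Lemma \ref{lem-approx} in $B_r(z)$.
Then \eqref{bd} applies with $A=(m^*(r)+C)r^{1/2-\eps}$.
For $\vartheta\le\frac14$ this gives
\[m(\vartheta r)\le C\vartheta^\eps\bigl(m^*(r)+1\bigr)+C\vartheta^{-1/2}.\]
Fix $\vartheta$ with $C\vartheta^\eps\le\frac12$.
Since $m^*$ is nonincreasing, we get $m(r)\le\frac12m^*(r)+C_\eps$ for $r\le\vartheta/16$.
For larger $r$ we simply have $m(r)\le C_\eps$.
Hence $m^*(r)\le\frac12m^*(r)+C_\eps$ for all $r>0$, and \eqref{growth} follows.

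\vspace{2mm}

\emph{Step 3.}
Fix $\tau\in(0,1)$ with $(1-\tau)(1-n/p)>\frac12$, and take $\eps=\alpha\tau/2$.
Let $x_0\in\Omega\cap B_{5/8}$ and $d_0=d(x_0)$.
Let $\rho\le d_0/2$ be small, and $r=\rho^{1-\tau}$.
By \eqref{growth}, or trivially if $d_0\ge\frac1{24}$, we have $|u|\le C(d_0+R)^{1/2-\eps}$ in $B_R(x_0)$ for all $R>0$.

We choose $h$ as in Step 1.
If $d_0\le r/8$, then $B_\rho(x_0)\subset B_{r/4}(z)$, and we use \eqref{bd} with $A=Cr^{1/2-\eps}$.
If $d_0>r/8$, we use \eqref{int} with $A=Cd_0^{1/2-\eps}$, together with $\osc_{B_\rho(x_0)}d^{-1/2}\le C\rho\,d_0^{-3/2}$.
In both cases,
\[\osc_{B_\rho(x_0)}\,h/d^{1/2}\le Cr^{-\eps}(\rho/r)^\alpha\le C\rho^{\alpha\tau/2}.\]
Since $d\ge\rho$ in $B_\rho(x_0)$, we also have $|u-h|/d^{1/2}\le Cr^{1-n/p}\rho^{-1/2}$ there.
By the choice of $\tau$, there is $\gamma>0$ such that
\begin{equation}\label{whitney}
\osc_{B_\rho(x_0)}\,u/d^{1/2}\le C\rho^\gamma.
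\end{equation}

As $\Omega$ is Lipschitz, two nearby points $x,y\in\Omega\cap B_{1/2}$ can be joined by a chain of such balls, with radii at most $C|x-y|$ and with a bounded number of balls of each dyadic size.
Summing \eqref{whitney} along the chain, we bound the $C^\gamma$ seminorm of $u/d^{1/2}$.
In the same way each point can be joined to the region $\{d\ge c\}$, where $|u|/d^{1/2}\le C$.
This completes the proof.
\end{proof}

\end{document}
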